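\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{restate}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hF}{\widehat{\mathbb{F}}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sVect}{\mathsf{sVect}}
\DeclareMathOperator{\Hom}{Hom}
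\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\MH}{MH}

\title{Modular Homology and the Projective Moduli Space\\ of Lagrangian Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Mapping class groups act on the differential graded conformal blocks of a not necessarily semisimple modular category. The homology of the homotopy orbits is called modular homology. We show that its growth in the genus $g$ is governed by a moduli space. First we prove that Lagrangian algebras, and hence the indecomposable exact module categories over any finite tensor category, are the points of a \emph{projective} scheme. For an anomaly-free modular category in characteristic zero, let $d$ be the dimension of the moduli space of Lagrangian superalgebras with trivial twist. We prove that modular homology grows at most like $g^d$ in each degree, that this order is attained in degree zero, and that modular homology vanishes in a linear range if the moduli space is empty. Moreover, every mapping class group invariant of large genus comes from correlators of Lagrangian superalgebras and of their infinitesimal deformations.
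\end{abstract}

\tableofcontents

\section{Introduction and outlook}

This article concerns the mapping class group invariants of a \emph{modular category} $\C$ and their derived analogues. A modular category is a finite ribbon category with non-degenerate braiding; semisimplicity is not required. Let $\F=\int^{Y\in\C}Y^\vee\otimes Y$ be its canonical coend, and let $\Gamma_g$ be the mapping class group of a surface of genus $g$ with one boundary circle. Lyubashenko \cite{Lyu95,Lyu96} constructed a projective action of $\Gamma_g$ on $\F^{\otimes g}$. Given a boundary label $X\in\C$ and a projective resolution $Q_\bullet$ of the unit $I$, it induces an action on the differential graded conformal block
\begin{equation}\label{block}
\C(X,Q_\bullet\otimes\F^{\otimes g}).
\end{equation}
For projective $X$, this complex is equivalent to the ordinary block $\C(X,\F^{\otimes g})$. For $g=1$ and $X=I$, Schweigert and Woike identified it with the Hochschild complex of $\C$ \cite[Theorem~3.9]{SW19}. They closed their paper by asking for the homotopy orbits of the mapping class group action, whose homology they called \emph{modular homology} \cite[Remark~4.14]{SW19}. The actions have since been constructed in all genera \cite{SW21,LMSS} and placed in a derived field theory \cite{Neg}. We study the orbits as the genus varies.

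Orbits require a linear action. We call $\C$ \emph{anomaly-free} if the projective actions lift, which is always the case for $\C\boxtimes\C^{\mathrm{rev}}$. We then write $\MH_i(g;X)$ for the $i$-th homology of $\Gamma_g$ with coefficients in \eqref{block}. Two lines of earlier work suggest what to expect in degree zero.
\begin{enumerate}
\item[(1)] \emph{Correlators.} Suitable commutative Frobenius algebras in $\C$ produce invariants in every genus, also without semisimplicity \cite{FS17}. These are the correlators of a conformal field theory.
\item[(2)] \emph{Large genus.} For a finite group $G$, the number of mapping class group orbits of $G$-bundles is eventually constant \cite{DT}. For unitary semisimple categories, it has been conjectured that all invariants of large genus are linear combinations of correlators of Lagrangian algebras, see \cite{DySh} and \cite[Section~3.1]{Bar}.
\end{enumerate}
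In a non-semisimple category, Lagrangian algebras can move in continuous families, and one cannot expect stabilization. Our first result says that these families are always compact and that finitely many of them suffice.

\begin{restate}{Theorem~\ref{thmmoduli} and Corollary~\ref{cormodules}}
The simple commutative algebras in a braided finite tensor category have a coarse moduli space which is a projective scheme. In particular, the indecomposable exact module categories over any finite tensor category are the points of a projective scheme.
\end{restate}

This holds in every characteristic. Continuous families of module categories were found in \cite{EO}, and a Lagrangian Grassmannian appears in an example in \cite{BN}. The closest general result we know is Meir's construction of an affine moduli space of Hopf cocycles \cite{Meir}, which concerns module categories of rank one.

Now let the characteristic be zero. The Lagrangian superalgebras in $\C$ with trivial twist form a projective variety $\M(\C)$, possibly reducible or empty (Section~\ref{seccorr}). Its purely even points are ordinary Lagrangian algebras, each of which presents $\C$ as a Drinfeld center. Our main result is the following.

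\begin{restate}{Theorem~\ref{thmgrowth}}
Let $\C$ be an anomaly-free modular category in characteristic zero.
\begin{enumerate}
\item[\rm(1)] If $\M(\C)$ is empty, there is an $N$ such that $\MH_i(g;X)=0$ for all $i$, all $X$ and all $g\ge (N+1)i+N$.
\item[\rm(2)] If $\M(\C)$ has dimension $d\ge0$, then $\dim\MH_i(g;X)=O(g^d)$ for all $i$ and $X$. For projective $X$, this dimension is a quasi-polynomial in $g$ for large $g$. Its degree is exactly $d$ if $i=0$ and $X$ is a projective generator.
\end{enumerate}
\end{restate}

The blocks themselves grow exponentially. We also determine where their invariants come from.

\begin{restate}{Theorem~\ref{thmspan}}
Under the same hypotheses, for large $g$ and projective $X$, every $\Gamma_g$-invariant linear form on $\C(X,\F^{\otimes g})$ is a sum of coefficients of correlators of infinitesimally deformed Lagrangian superalgebras.
\end{restate}

The proofs rest on the observation that the coinvariants $B=\bigoplus_g(\F^{\otimes g})_{\Gamma_g}$ form a commutative algebra. Section~\ref{secalg} develops the commutative algebra that we need. It relies on the theorem of Coulembier, Stroi\'nski and Zorman that simple algebras are exact \cite{CST}. In Section~\ref{sechom} we prove that the higher homology is finitely generated over $B$. This adapts the method of Ellenberg, Venkatesh and Westerland \cite{EVW}; polynomial stability for Hurwitz spaces was obtained in \cite{BM,DaSc}. In Section~\ref{secmain} we identify the maximal ideals of $B$ with Lagrangian superalgebras and deduce the last two theorems.

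We do not determine the coefficients of the quasi-polynomials, nor their exact degree for $i>0$. We expect this to require a derived version of $\M(\C)$.

\subparagraph{Conventions.} The field $k$ is algebraically closed. Its characteristic is arbitrary in Sections~\ref{secalg} and~\ref{sechom}, and zero in Section~\ref{secmain}. We follow \cite{EGNO} for finite tensor categories and Frobenius--Perron dimensions. Tensor subcategories are closed under subquotients and duals. Algebras and modules may be ind-objects, and we call them \emph{finite} if they have finite length. Simple algebras are always understood to be finite, and modules are right modules.

\section{Commutative algebras in a braided finite tensor category}\label{secalg}

In this section, $\E$ is a braided finite tensor category with a projective generator $P$. In a commutative algebra, the product of subobjects is commutative. Hence submodules are two-sided ideals, and a nilpotent subobject generates a nilpotent ideal. Module maps between ideals are bimodule maps. A module is \emph{local} if its action is invariant under the double braiding. We use the following results.
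\begin{enumerate}
\item[(E1)] A finite algebra has a greatest nilpotent ideal. This ideal is zero if and only if the algebra is a product of simple algebras, if and only if the algebra is exact \cite{CST}.
\item[(E2)] If $A$ is a simple commutative algebra, the category $\E_A$ of finite $A$-modules is a finite tensor category, and $U=-\otimes A:\E\to\E_A$ is a tensor functor. The local modules form a tensor subcategory, which inherits the braiding of $\E$ \cite{SY}.
\end{enumerate}

\subsection{The moduli space of simple commutative algebras}

An object $A$ is determined by the $\End(P)$-module $W=\E(P,A)$. By right exactness, $\E(P,A\otimes A)$ is a quotient of $W\otimes W\otimes\E(P,P\otimes P)$. A commutative algebra with $W=k^n$ is therefore given by three linear maps
\begin{equation}\label{tensors}
W\otimes\End(P)\to W,\qquad W\otimes W\otimes\E(P,P\otimes P)\to W,\qquad \E(P,I)\to W
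\end{equation}
subject to polynomial equations. These equations define a closed invariant subscheme $Z_n$ of a faithful representation of $\GL_n$. Its orbits are the isomorphism classes. A \emph{family} of algebras over a scheme consists of the same data on a vector bundle $W$.

\begin{theorem}\label{thmmoduli}
The simple commutative algebras in $\E$ have a coarse moduli space which is a projective scheme over $k$. Their automorphism groups are finite.
\end{theorem}

\begin{proof}
If $A$ is simple, then $n=\dim\Hom_A(UP,A)\le\FP P$. So only finitely many $n$ occur, and we fix one.

We use King's form of the Hilbert--Mumford criterion \cite[Proposition~2.5]{King} for the character $\chi=\det^{-1}$. A point $z$ is semistable if and only if $\langle\chi,\lambda\rangle\ge0$ for every one-parameter subgroup $\lambda$ such that $\lim_{t\to0}\lambda(t)z$ exists. It is stable if and only if this inequality is strict for all non-trivial such $\lambda$.

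Let $W=\bigoplus W_i$ be the weight decomposition for $\lambda$, and put $F^i=\bigoplus_{j\ge i}W_j$. By \eqref{tensors}, the limit exists exactly if the $F^i$ are subobjects, $F^iF^j\subset F^{i+j}$, and the unit lies in $F^0$. Moreover,
\[
\langle\chi,\lambda\rangle=-\sum_i i\dim W_i .
\]
In such a filtration, $F^1$ is nilpotent and hence generates a nilpotent ideal. If $A$ is exact, this forces $F^1=0$, so $A$ is stable. If $A$ is not exact, it has a nilpotent ideal $N\neq0$. The filtration by the powers of $N$ has $\langle\chi,\lambda\rangle<0$, so $A$ is unstable. Thus the stable and the semistable points are both precisely the exact algebras. They consequently have a geometric quotient which is projective over $\operatorname{Spec}k[Z_n]^{\GL_n}$, and their stabilizers are finite.

The filtration with $F^0=I$ and $F^{-1}=A$ degenerates any algebra to the square-zero extension $I\oplus A/I$. A composition series then degenerates $A/I$ to a semisimple object. So $Z_n$ has finitely many closed orbits, and $\operatorname{Spec}k[Z_n]^{\GL_n}$ is finite. The quotient is therefore projective over $k$.

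It remains to see that the simple algebras are open and closed among the exact ones. They are characterized by $\dim\E(I,A)=1$, which is an open condition. Now consider a family over $k[[t]]$ whose special fiber is a non-trivial product. Modulo $t^j$, it is a finite algebra with two comaximal ideals whose product is nilpotent. High powers of these ideals decompose it as a product, compatibly in $j$. Hence the generic fiber is a non-trivial product as well, and the simple locus is closed.
\end{proof}

A \emph{Lagrangian algebra} in a non-degenerate $\E$ is a simple commutative algebra $L$ with $(\FP L)^2=\FP\E$. Composition factors are locally constant in families, so Lagrangian algebras form a union of connected components.

\begin{corollary}\label{cormodules}
The equivalence classes of indecomposable exact module categories over a finite tensor category $\mathcal A$ are the $k$-points of a projective scheme, namely the moduli space of Lagrangian algebras in the Drinfeld center $Z(\mathcal A)$.
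\end{corollary}

\begin{proof}
Such a module category amounts to a finite tensor category $\mathcal B$ with an invertible $\mathcal A$-$\mathcal B$-bimodule, up to equivalence of $\mathcal B$. Invertible bimodules correspond to braided equivalences $Z(\mathcal A)\simeq Z(\mathcal B)$, see \cite[Section~8.12]{EGNO} and \cite{DN}. The pair formed by $\mathcal B$ and such an equivalence amounts to a Lagrangian algebra $L$, with $\mathcal B=Z(\mathcal A)_L$ \cite{SY}.
\end{proof}

\subsection{Hilbert series of graded commutative algebras}

We call a graded commutative algebra $B$ \emph{standard} if $B_0=I$ and $B$ is generated by a finite $B_1$. The functor $\E(P,-)$ identifies $B$-modules with modules over the ordinary graded algebra
\[
\Lambda(B)=\End_B(P\otimes B)=\bigoplus_n\E(P,P\otimes B_n).
\]
Since $P$ is a projective generator, $\Lambda(B)$ is generated in degrees $0$ and $1$. Likewise $\E(P,B_n)\cdot\Lambda(B)_1=\E(P,B_{n+1})$.

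We need the following form of the theorems of Hilbert. For symmetric fusion categories, see \cite{Ven}. We include a proof because we know of no published one in this generality.

\begin{proposition}\label{prophilbert}
Let $B$ be standard.
\begin{enumerate}
\item[\rm(1)] Every finitely generated graded $B$-module $M$ is Noetherian. For projective $Q$, the function $n\mapsto\dim\E(Q,M_n)$ is a quasi-polynomial for large $n$.
\item[\rm(2)] Let $\delta$ be the maximum over $r$ of the dimension of the variety of isomorphism classes of $r$-dimensional simple $\Lambda(B)$-modules. If $\delta=0$, then $B$ is finite. Otherwise the quasi-polynomial $\dim\E(P,B_n)$ has degree $\delta-1$.
\end{enumerate}
\end{proposition}

We call $B$ \emph{prime} if products of non-zero graded ideals are non-zero. The next lemma uses Razmyslov's observation that alternating expressions absorb traces \cite{Raz}.

\begin{lemma}\label{lemprime}
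Let $B$ be standard, prime and not finite. Assume that its graded ideals are finitely generated and that $H(t)=\sum_n\FP(B_n)t^n$ converges for $0<t<1$. Then $\Lambda(B)$ embeds in a finite-dimensional algebra over a field. Moreover, some graded ideal $J$ has a non-zero module endomorphism of positive degree.
\end{lemma}

\begin{proof}
Call a graded module \emph{torsion} if each of its finite subobjects is annihilated by a non-zero graded ideal. Then $B$ has no torsion, and it is simple in the quotient of the category of graded modules by the torsion modules. Let $K$ be its graded endomorphism ring there. Homogeneous elements of $K$ are represented by module maps from non-zero ideals to $B$, and the non-zero ones are invertible. Since they are bimodule maps, $K$ is commutative and multiplication in $B$ is $K$-multilinear.

Put $W=\E(P,B)$. Let $x_1,\dots,x_r\in W$ be $K$-linearly independent and homogeneous of degrees $d_i$. By simplicity, the module map
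\begin{equation}\label{dense}
(x_1,\dots,x_r):P\otimes B\to B^r
\end{equation}
has torsion cokernel. As $B$ has no torsion, the dual map $B^r\to P^\vee\otimes B$ is injective. Hence $\sum_it^{d_i}H(t)\le\FP(P)H(t)$. Letting $t\to1$ gives $r\le\FP P$, so $KW$ is finite-dimensional over $K$. The same argument for $P^\vee\otimes P$ shows that $K\Lambda(B)$ is finite-dimensional over $K$. Passing to the fraction field of $K$ proves the first claim.

Now let $x_1,\dots,x_r$ be a basis of $KW$. For $y_i\in W$, define
\[
y_1\wedge\dots\wedge y_r=\sum_{\pi\in S_r}\operatorname{sgn}(\pi)\,y_{\pi(1)}\cdots y_{\pi(r)}:P^{\otimes r}\to B ,
\]
and let $J$ be the ideal generated by the images of these maps. The $r$-th tensor power of \eqref{dense} has torsion cokernel, so its components are linearly independent. Thus $x_1\wedge\dots\wedge x_r\ne0$, and $J\neq0$.

A homogeneous $u\in\Lambda(B)$ acts $K$-linearly on $KW$ and preserves $W$. Let $\sigma_j(u)\in K$ be its trace on the $j$-th exterior power; it has degree $j\deg u$. The product $\sigma_j(u)\,y_1\wedge\dots\wedge y_r$ is the sum of the wedges obtained by applying $u$ to exactly $j$ of the $y_i$. Therefore $\sigma_j(u)$ defines an endomorphism of $J$. It is well defined because $B$ has no torsion.

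Suppose that $\sigma_j(u)=0$ for all $j\ge1$ and all homogeneous $u$ of positive degree. These $u$ then act as a semigroup of nilpotent matrices. By Levitzki's theorem, any product of $r$ of them acts as zero. This gives $\E(P,B_r)=0$, although $B$ is not finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prophilbert}]
(1) By passing to leading terms, it suffices to verify the chain condition for graded submodules. Call $B$ \emph{good} if (1) holds. A good algebra is finitely presented. Indeed, if $R$ is the ideal of relations in the tensor algebra on a finite generating object $Y$ of degree one, then $R/(Y\otimes R)=\ker(Y\otimes B\to B)$ is a finitely generated module.

Suppose that $B$ is not good. If the quotient by the union of a chain of graded ideals is good, then this union is finitely generated and belongs to the chain. By Zorn's lemma, we may thus assume that all proper graded quotients of $B$ are good.

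Every non-zero graded ideal contains a non-zero finitely generated one, and hence is finitely generated. The algebra $B$ is prime: if $JJ'=0$, then $M$ is an extension of the $B/J$-module $M/MJ$ by the $B/J'$-module $MJ$. Put $b_m=\FP B_m$. For each $n\ge 1$, a non-zero map $P\to B_n$ generates an ideal with good quotient. Hence $b_{m+n}\le\FP(P)\,b_m+p_n(m)$ for a polynomial $p_n$. It follows that $\limsup b_m^{1/m}\le(\FP P)^{1/n}$ for every $n$.

Lemma~\ref{lemprime} now gives a non-zero $\sigma:J\to J$ of degree $e>0$. For a finitely generated graded module $M$, put $N=M\otimes_BJ$. The kernel and cokernel of $N\to M$ are annihilated by $J$. The kernel and cokernel of $\sigma$ on $N$ are annihilated by the non-zero ideal $\sigma J$. In particular, $N/\sigma N$ is Noetherian. The associated graded of the $\sigma$-adic filtration of $N$ is a quotient of $(N/\sigma N)[\sigma]$, so $N$ is Noetherian by Hilbert's argument. Hence so is $M$.

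The four kernels and cokernels are now finitely generated modules over good algebras. So the Hilbert series of $M$, multiplied by $1-t^e$, is rational with all non-zero poles at roots of unity. Thus $B$ is good, a contradiction.

(2) By (1), some finite product of graded prime ideals is zero. Applying Lemma~\ref{lemprime} to the corresponding quotients shows that $\Lambda(B)$ satisfies a polynomial identity. It is also finitely generated and right Noetherian. The Gelfand--Kirillov dimension of such an algebra is the maximum over its prime quotients. For a prime quotient, it is the transcendence degree of the center \cite[Theorem~10.10]{KL}, which is the dimension of the variety of its simple modules of maximal dimension \cite{Pro}. Every irreducible component of a variety of simple modules arises from a prime quotient in this way. So the Gelfand--Kirillov dimension is $\delta$. Since $\dim\Lambda(B)_n$ and $\dim\E(P,B_n)$ are bounded by constant multiples of each other, the claim follows.
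\end{proof}

\begin{corollary}\label{corkrull}
Let $B$ be a finitely generated commutative algebra, $\n$ an ideal, and $Y\subset\bigcap_j\n^j$ a finite subobject. Then the annihilator $\mathfrak a$ of $Y$ satisfies $\mathfrak a+\n=B$.
\end{corollary}

\begin{proof}
Every finitely generated commutative algebra is a quotient of a standard one, so its finitely generated modules are Noetherian. Applied to $B$ and then to the Rees algebra $\bigoplus_j\n^j$, this gives the Artin--Rees lemma. The module $B/\mathfrak a$ embeds into $Y^\vee\otimes B$, and its image lies in $(Y^\vee\otimes B)\n^j$ for every $j$. Hence $(B/\mathfrak a)\n=B/\mathfrak a$.
\end{proof}

\section{The modular homology of a modular category}\label{sechom}

From now on, $\C$ is a modular category with twist $\theta$, and $\iota_Y:Y^\vee\otimes Y\to\F$ are the structure maps of its coend. We first assemble the homology groups of all genera into modules over one commutative algebra. Then we prove that these modules are finitely generated.

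\subsection{Mapping class group actions}\label{secmcg}

Let $\Gamma_g^n$ be the mapping class group of the surface of genus $g$ with one outer boundary circle and $n$ further parametrized holes. Holes with equal labels may be permuted. We use the following properties of Lyubashenko's construction \cite{Lyu95,Lyu96}; see \cite{DGGPR,MW} for the description through handlebodies.
\begin{enumerate}
\item[(M1)] The group $\Gamma_g^n$ acts projectively on $\F^{\otimes g}\otimes N_1\otimes\dots\otimes N_n$, naturally in the labels $N_j$. Boundary connected sum corresponds to the tensor product. Joining two holes labeled $Y^\vee$ and $Y$ to a handle corresponds to $\iota_Y$.
\item[(M2)] Draw diagrams in a handlebody, with a strand through each handle. The mapping classes that extend to the handlebody act linearly by moving diagrams, and this agrees with (M1) up to scalars. In particular, the Dehn twist about a meridian applies $\theta$ to the strands that meet its disk. The exchange of two neighboring handles acts by the braiding.
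\end{enumerate}

\begin{definition}
The category $\C$ is \emph{anomaly-free} if the projective action of $\Gamma_g$ on $\F^{\otimes g}$ lifts to a linear one for all $g\ge3$.
\end{definition}

Assume this. The lifts are unique, since $\Gamma_g$ is perfect for $g\ge3$ \cite{FM}. We define them for $g<3$ by restriction, and they are then compatible with boundary connected sum. We normalize the action of $\Gamma_g^n$ by setting all $N_j=I$.

On the handlebody group, the lift differs from the action in (M2) by a character. Twists about non-separating meridians are conjugate in this group. After increasing the genus, a lantern relation among seven non-separating meridians shows that the character is trivial on these twists. A lantern relation with one separating meridian then shows that it is trivial on all meridian twists. The square of the exchange of two handles is a product of meridian twists. So the exchange acts by $\varepsilon$ times the braiding, where $\varepsilon=\pm1$.

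To absorb this sign, put $\E=\C\boxtimes\sVect$, where $\sVect$ has the trivial twist and the odd line $\Pi$. (In characteristic two, put $\E=\C$.) Let $\hF=\F$ if $\varepsilon=1$, and $\hF=\Pi\F$ otherwise. Define
\[
M_q=\bigoplus_{g\ge0}H_q(\Gamma_g;\hF^{\otimes g}),\qquad B=M_0 .
\]
Each summand is a finite object, because $\Gamma_g$ has a finite classifying space. Boundary connected sum makes $B$ an algebra and $M_q$ a graded $B$-module. The algebra $B$ is a quotient of the tensor algebra of $\hF$ on which the braiding acts trivially, so it is standard.

The functors $\C(X,Q_p\otimes-)$ are exact. Hence there is a spectral sequence
\begin{equation}\label{hyper}
E^1_{p,q}=\C\big(X,Q_p\otimes H_q(\Gamma_g;\F^{\otimes g})\big)\Longrightarrow\MH_{p+q}(g;X).
\end{equation}
For projective $X$, we simply have $\MH_i(g;X)=\C(X,H_i(\Gamma_g;\F^{\otimes g}))$.

\subsection{Finite generation}

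\begin{theorem}\label{thmfg}
For an anomaly-free modular category in any characteristic, each $M_q$ is a finitely generated $B$-module. If $B_N=0$, then $M_q$ vanishes in all genera $g\ge(N+1)q+N$.
\end{theorem}

\begin{proof}
The group $\Gamma_g$ acts on the semi-simplicial set of tethered handles, which is $(g-3)/2$-connected, see \cite{HV} and \cite[Section~5.6]{RWW}. It acts transitively on the simplices with $p$ vertices, with stabilizer $\Gamma_{g-p}$. The face maps are given by exchanges of handles. Summing over $g$, we obtain a first quadrant spectral sequence with
\[
E^1_{p,q}=M_q\otimes\hF^{\otimes p},
\]
whose genus $g$ part converges to zero for $p+q\le(g-1)/2$. Its first differential is $d_p=\sum_{j=1}^p(-1)^{j-1}\partial_j$. Here $\partial_j$ braids the $j$-th copy of $\hF$ to the front and lets it act on $M_q$.

Let $B$ act on $M_q\otimes\hF^{\otimes p}$ by moving past $\hF^{\otimes p}$ with the same crossings. Then $d_p$ is $B$-linear, because $B$ is commutative. The action of $\hF$ is the map $\partial_{p+1}=\pm(d_{p+1}-d_p\otimes\id)$, so it is null-homotopic. Hence $B_+=\bigoplus_{g>0}B_g$ annihilates $E^2_{p,q}$. If $M_q$ is finitely generated, then so is $E^2_{p,q}$ by Proposition~\ref{prophilbert}, and therefore $E^2_{p,q}$ is finite.

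We now use induction on $q$. In genus $g>2q$, the term $E^2_{0,q}=M_q/M_qB_+$ must be killed by differentials. Their sources are subquotients of $E^2_{r,q-r+1}$ for $2\le r\le q+1$, which are finite by the induction hypothesis. So $M_q/M_qB_+$ is finite, and $M_q$ is finitely generated.

Suppose that $B_N=0$, and let $t_q$ be the largest genus in which $M_q$ is non-zero. The same argument gives
\[
t_q\le N-1+\max\big(2q,\ \max_{r\ge2}(t_{q-r+1}+r)\big).
\]
By induction, $t_q\le(N+1)q+N-1$.
\end{proof}

\section{Lagrangian algebras and large genus}\label{secmain}

In this section, $k$ has characteristic zero and $\C$ is anomaly-free. We determine the maximal ideals of $B$ and then prove the main theorems. We allow odd morphisms in $\E=\C\boxtimes\sVect$, write $\Hom^s$ for the resulting super vector spaces, and suppress Koszul signs.

\subsection{Correlators of Lagrangian superalgebras}\label{seccorr}

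\begin{definition}
A module over an algebra $L$ in $\E$ is \emph{trivial} if it is a direct sum of copies of $L$ and $\Pi L$. A \emph{Lagrangian superalgebra} is a simple commutative algebra in $\E$ all of whose finite local modules are trivial. We denote by $\M(\C)$ the set of isomorphism classes of Lagrangian superalgebras $L$ with $\theta_L=\id$.
\end{definition}

\begin{lemma}\label{lemclosed}
A simple commutative algebra $L$ in $\E$ is a Lagrangian superalgebra if and only if $(\FP L)^2=\FP\C$. Hence $\M(\C)$ is a closed subvariety of the projective scheme of Theorem~\ref{thmmoduli}.
\end{lemma}

\begin{proof}
The local modules form the centralizer of the image of $\E$ in $Z(\E_L)$, as in \cite{SY}. This image is equivalent to $\E$, since $\C$ is non-degenerate and $\Pi L$ has self-braiding $-1$. In a non-degenerate category, the dimensions of a tensor subcategory and of its centralizer multiply to the total dimension \cite{Shi}. So the category of local modules has dimension
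\[
\frac{(\FP\E_L)^2}{\FP\E}=\frac{2\FP\C}{(\FP L)^2}.
\]
It contains the trivial modules, which form a subcategory of dimension $2$. This proves the first claim. The dimension is locally constant in families, and $\theta_L=\id$ is a closed condition.
\end{proof}

We next study maps out of one handle. Let $A$ be a simple commutative algebra in $\E$ with $\theta_A=\id$. An $A$-module is then local if and only if its twist is $A$-linear. Let $\varphi:\F\to A$ be non-zero and homogeneous. By duality, $\varphi\iota_Y$ gives a map $Y\to Y\otimes A$. It extends to a module endomorphism
\[
\varphi_Y:UY\to UY,
\]
natural in $Y\in\E$. We denote its image by $K_Y$.

For a local module $N$ with action $\mu$, let $\pi_N:\F\otimes N\to N$ be given by $\varphi$ and the action. Under duality, $\pi_N(\iota_Y\otimes\id)$ is the endomorphism $\varphi_Y\otimes_A\id_N$ of $UY\otimes_AN=Y\otimes N$.

The kernel of $\Gamma_g^1\to\Gamma_g$ acts on $\F^{\otimes g}\otimes N$ by pushing the hole along framed loops \cite{FM}. For $g=1$, it is generated by $\theta_N$ and the following three pushes, which we read off from (M2).
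\begin{itemize}
\item The push along the outer boundary is the double braiding of $\F$ with $N$. It fixes $\pi_N$, because $N$ is local.
\item The push $b$ along the meridian is induced by the double braiding of $Y$ with $N$ on $Y^\vee\otimes Y\otimes N$.
\item The push $a$ along the longitude drags the strand $N$ through the handle, which is then labeled by $Y\otimes N$.
\end{itemize}
Consequently, $\pi_N$ is fixed by $a$ with some framing if and only if there is an integer $j$ with
\begin{equation}\label{longitude}
(\id_Y\otimes\mu)\circ\varphi_{Y\otimes N}=(\varphi_Y\otimes_A\theta_N^{\,j})\circ(\id_Y\otimes\mu)\ :\ U(Y\otimes N)\to Y\otimes N
\end{equation}
for all $Y$. We call $N$ \emph{transparent} if $\pi_Nb=\pi_N$.

\begin{lemma}\label{lemhandle}
\begin{enumerate}
\item[\rm(1)] The module $A$ is transparent if and only if all $K_Y$ are local. In this case, a local module $N$ is transparent if and only if it centralizes all $K_Y$.
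\item[\rm(2)] The map $\pi_A$ is fixed by $a$ if and only if the $\varphi_Y$ extend to a natural endomorphism of the identity of $\E_A$.
\item[\rm(3)] Suppose that $\varphi$ is $\Gamma_1$-invariant and that $A$ is transparent. Then $\pi_A$ is fixed by all pushes. Moreover, every transparent module lies in the tensor subcategory $\K\subset\E_A$ generated by $\Pi A$ and the $K_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $A$ is transparent, then $\theta_{K_Y}\varphi_Y=\varphi_Y\theta_{Y\otimes A}=\varphi_Y(\theta_Y\otimes\id)$. So $\theta_{K_Y}$ is $A$-linear, and $K_Y$ is local. Now suppose that all $K_Y$ are local. The map $\varphi_Y\otimes_A\id_N$ is a surjection $Y\otimes N\to K_Y\otimes_AN$ followed by an injection, and the surjection intertwines the double braidings. This proves the criterion for $N$. For $N=A$ it gives the converse of the first claim.

(2) For $N=A$, equation \eqref{longitude} is naturality with respect to $\id_Y\otimes\mu$. Every map between free modules has the form $(\id\otimes\mu)\circ Uf$, and every module is the cokernel of such a map.

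(3) The group of pushes that fix $\pi_N$ is stable under $\Gamma_1$. Up to inversion, $\Gamma_1$ acts transitively on the based non-separating simple loops. So if $b$ fixes $\pi_N$, then so does $a$ with some framing. For $N=A$, this is the first claim. In general, comparing images in \eqref{longitude} shows that $K_Y\otimes_AN$ is a quotient of $K_{Y\otimes N}$, up to parity. Choose $Y$ with $K_Y\ne0$. Then $N$ is a quotient of $K_Y^\vee\otimes_AK_Y\otimes_AN\in\K$.
\end{proof}

We write $\varphi^g:\F^{\otimes g}\to A$ for $\varphi^{\otimes g}$ followed by multiplication. The next proposition is a version for exact algebras of the construction of correlators in \cite{FS17}.

\begin{proposition}\label{propcorr}
Let $L\in\M(\C)$. The maps $\varphi:\F\to L$ for which $\pi_L$ is fixed by all pushes form a line. Each of them is even as a map $\hF\to L$, and $\varphi^g$ is $\Gamma_g$-invariant for all $g$.
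\end{proposition}

We call a non-zero such $\varphi$ a \emph{handle morphism}, and the $\varphi^g$ its \emph{correlators}. They define an algebra map $B\to L$.

\begin{proof}
We first determine the socle of the projective cover $P_L$ of the unit of $\E_L$. The dual $L^\vee$ in $\E$ is an $L$-module with trivial twist. So it is local, and $L^\vee\cong\Pi^eL$ for some $e\in\{0,1\}$. The right adjoint $-\otimes L^\vee$ of the forgetful functor is therefore $\Pi^eU$. A modular category is unimodular, so the modified trace \cite{GKP} gives $\E(M,Q)\cong\E(Q,M)^*$ for projective $Q$. We obtain natural isomorphisms
\[
\Hom_L(M,\Pi^eUQ)\cong\E(M,Q)\cong\E(Q,M)^*\cong\Hom_L(UQ,M)^* .
\]
Hence the Nakayama functor $\nu$ of $\E_L$ satisfies $\nu U\cong\Pi^eU$ on projectives, and by right exactness everywhere. In particular, $\nu L\cong\Pi^eL$. Since $\nu$ is an equivalence that takes projective covers to injective hulls, $P_L$ has socle $\Pi^eL$.

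By Lemma~\ref{lemhandle}, the maps $\varphi$ in question correspond to the natural endomorphisms of the identity of $\E_L$ that commute with $\Pi$ and have trivial images. Such an endomorphism vanishes on all indecomposable projectives except $P_L$ and $\Pi P_L$. On these two, it is a multiple of the map from the top to the socle. Conversely, this formula is natural: a non-invertible map between indecomposable projectives lands in the radical and kills the socle. So we obtain a line, of parity $e$.

Let $C_g$ be the largest quotient module of $\F^{\otimes g}\otimes L$ for which the projection is fixed by all pushes of $L$. The push along the boundary shows, as in Lemma~\ref{lemhandle}(1), that $C_1$ is local. So $C_1$ is trivial, and $C_1\cong\Pi^eL$ by the previous paragraph. The pushes around the individual handles generate all pushes. Those around the $j$-th handle impose the relations of $C_1$ on the $j$-th factor of $\F^{\otimes g}\otimes L=(U\F)^{\otimes_Lg}$. Hence $C_g=C_1^{\otimes_Lg}$, and the push-invariant maps $\F^{\otimes g}\to L$ form the line spanned by $\varphi^g$.

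The group $\Gamma_g$ normalizes the pushes and so preserves this line. It acts trivially on it for $g\ge3$ because it is perfect, and for smaller $g$ by restriction. Finally, the exchange of two handles multiplies $\varphi^2$ by $\varepsilon(-1)^e$. So $\varepsilon=(-1)^e$.
\end{proof}

The line spanned by $\varphi^g$ was found without using a lift of the projective action, and requiring that $\varphi^g$ be fixed defines such a lift. So any modular category with $\M(\C)\neq\emptyset$ is anomaly-free.

\subsection{The growth of modular homology}

The following classification links the mapping class groups to the moduli space.

\begin{proposition}\label{proppoints}
Taking the kernel of $B\to L$ gives a bijection between
\begin{itemize}
\item the isomorphism classes of pairs $(L,\varphi)$, with $L\in\M(\C)$ and $\varphi$ a handle morphism, and
\item the maximal ideals $\m\neq B_+$ of $B$ for which $B/\m$ is finite.
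\end{itemize}
\end{proposition}

\begin{proof}
A nilpotent ideal of the image of $B\to L$ generates a nilpotent ideal of $L$, so it is zero. The image has no non-trivial idempotents, since $\E(I,L)=k$. By (E1) it is simple. Thus the kernel is maximal, and it differs from $B_+$ because $\varphi\neq0$.

\emph{Surjectivity.} Let $A=B/\m$, and let $\varphi:\hF\to A$ be the induced non-zero map. The maps $\varphi^g$ are invariant and jointly surjective. We draw three consequences from meridian twists.
\begin{itemize}
\item The boundary twists give $\theta_A=\id$.
\item The double braiding of $Y$ with $\F^{\otimes h}$ on $Y^\vee\otimes Y\otimes\F^{\otimes h}$ is induced by meridian twists in $\Gamma_{1+h}$. Hence $A$ is transparent, and the $K_Y$ are local. The twist in $\Gamma_1$ now gives $\theta_{K_Y}\varphi_Y=\varphi_Y(\theta_Y\otimes\id)=\varphi_Y$, so $\theta_{K_Y}=\id$.
\item The double braiding of the middle factors of $Y^\vee\otimes Y\otimes Z^\vee\otimes Z$ is induced by meridian twists in $\Gamma_2$. On this object, the $A$-linear extension of $\varphi^2$ is a surjection onto $K_Y^\vee\otimes_AK_Y\otimes_AK_Z^\vee\otimes_AK_Z$, followed by the two evaluations. Its invariance says that $K_Y$ centralizes $K_Z^\vee$, and hence $K_Z$.
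\end{itemize}
So the category $\K$ of Lemma~\ref{lemhandle} is symmetric, with trivial twist. By Deligne's theorem \cite{Del}, there is a symmetric tensor functor $\K\to\sVect$. Its right adjoint takes the unit to a simple commutative algebra $L\in\K$ with $\K_L\simeq\sVect$. We regard $L$ as a simple commutative algebra in $\E$ that contains $A$. Its twist is trivial.

Since $\K$ is symmetric, $L$ is a transparent $A$-module. This is the same as saying that $L$ is transparent for the composite $\varphi:\F\to L$. So Lemma~\ref{lemhandle} applies to the pair $(L,\varphi)$. Its images $K_Y\otimes_AL$ are trivial modules. Every local $L$-module centralizes them, so it is transparent by part~(1) and trivial by part~(3). Thus $L\in\M(\C)$, and $\varphi$ is a handle morphism by part~(3).

\emph{Injectivity.} Let $(L,\varphi)$ and $(L',\varphi')$ have the same kernel $\m$, and put $A=B/\m$. Both $L$ and $L'$ are transparent $A$-modules, so both lie in $\K$. The modules $K_Y\otimes_AL'$ are local over $L'$, hence trivial. Therefore $-\otimes_AL'$ takes all of $\K$ to trivial modules. It follows that $L\otimes_AL'\cong R\otimes L'$ for a non-zero finite-dimensional commutative superalgebra $R$. A character of $R$ gives a map of $A$-algebras $L\to L'$. It is injective because $L$ is simple, and bijective because the dimensions agree. Being a map of $A$-algebras, it takes $\varphi$ to $\varphi'$.
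\end{proof}

\begin{theorem}\label{thmgrowth}
Let $\C$ be an anomaly-free modular category in characteristic zero.
\begin{enumerate}
\item[\rm(1)] If $\M(\C)$ is empty, there is an $N$ such that $\MH_i(g;X)=0$ for all $i$, all $X$ and all $g\ge(N+1)i+N$.
\item[\rm(2)] If $\M(\C)$ has dimension $d\ge0$, then $\dim\MH_i(g;X)=O(g^d)$ for all $i$ and $X$. For projective $X$, this dimension is a quasi-polynomial in $g$ for large $g$. Its degree is exactly $d$ if $i=0$ and $X$ is a projective generator.
\end{enumerate}
\end{theorem}

\begin{proof}
We compute the number $\delta$ of Proposition~\ref{prophilbert}. The finite-dimensional simple $\Lambda(B)$-modules are the finite simple $B$-modules. By (E1), the annihilator of such a module is a maximal ideal $\m$ with finite quotient. Each such $\m$ annihilates a non-empty finite set of simple modules.

If $\M(\C)$ is empty, then $\m=B_+$ by Proposition~\ref{proppoints}. So $\delta=0$, and $B$ is finite. Theorem~\ref{thmfg} and \eqref{hyper} give (1).

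Otherwise, consider the pairs formed by a point of some $Z_n$ that describes an $L\in\M(\C)$, and a handle morphism $\varphi$ of $L$. Invariance under pushes is an algebraic condition. So these pairs form a variety, fibered in punctured lines by Proposition~\ref{propcorr}. The group $\GL_n$ acts with finite stabilizers, and the orbits form a family of dimension $d+1$.

The $\Lambda(B)$-module $\E(P,P\otimes L)$ depends algebraically on the pair. It contains $\E(P,P\otimes B/\m)$, so its composition factors are exactly the simple modules annihilated by $\m$. By Proposition~\ref{proppoints}, these sets of composition factors are disjoint for distinct orbits. Together they contain all finite-dimensional simple modules except the finitely many annihilated by $B_+$. Being a composition factor is thus an algebraic correspondence with finite non-empty fibers on both sides. Hence $\delta=d+1$.

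By Proposition~\ref{prophilbert}, the quasi-polynomial of $B$ has degree $d$. By Theorem~\ref{thmfg}, each $M_q$ has a quasi-polynomial of degree at most $d$. Now \eqref{hyper} gives (2).
\end{proof}

The following consequence holds for every modular category in characteristic zero, anomalous or not.

\begin{corollary}
Let $P$ be a projective generator of $\C$, and put $V_g=\C(P,\F^{\otimes g})$. Then $\dim H^i(\Gamma_g;\End V_g)$ is a quasi-polynomial for large $g$, of degree at most $\dim\M(\C\boxtimes\C^{\mathrm{rev}})$. For $i=0$, that is, for the commutant of the representation $V_g$, equality holds.
\end{corollary}

\begin{proof}
For projective labels, the blocks of $\C^{\mathrm{rev}}$ are dual to those of $\C$ \cite{DGGPR}. So $\End V_g$ is a self-dual linear representation, and it is the block of $\C\boxtimes\C^{\mathrm{rev}}$ labeled by a projective generator. Apply Theorem~\ref{thmgrowth}.
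\end{proof}

\begin{example}
The dimension $d$ can be arbitrarily large. The symplectic fermion category of a symplectic space $\mathfrak h$ of dimension $2n$ is modular, with Frobenius--Perron dimension $2^{2n+2}$ \cite{FGR}. It contains the supermodules over the exterior algebra of $\mathfrak h$. Those on which a given Lagrangian subspace $\ell\subset\mathfrak h$ acts by zero form a symmetric subcategory of dimension $2^{n+1}$, with trivial twist. Its regular superalgebra lies in $\M(\C)$ by Lemma~\ref{lemclosed}, and it determines $\ell$. Hence $d\ge n(n+1)/2$, the dimension of the Lagrangian Grassmannian.
\end{example}

\subsection{All invariants of large genus come from correlators}

Let $L\in\M(\C)$ have a handle morphism $\varphi$. Let $R$ be a finite-dimensional local commutative superalgebra with maximal ideal $R_+$. An \emph{infinitesimal deformation} of $(L,\varphi)$ over $R$ consists of the following data:
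\begin{itemize}
\item a commutative $R$-algebra $L'$ in $\E$ with trivial twist, such that $\Hom^s(P,L')$ is free over $R$ and $L'/R_+L'=L$;
\item a lift $\varphi':\hF\to L'$ of $\varphi$ all of whose powers $\varphi'^g$ are invariant.
\end{itemize}
Lemma~\ref{lemthick} below shows that $L'$ determines $\varphi'$ up to a unit of $R$. A \emph{coefficient} of the correlator is a linear form $v\mapsto\ell(\varphi'^g\circ v)$ on $\C(X,\F^{\otimes g})$, where $\ell$ is a linear form on $\Hom^s(X,L')$.

\begin{theorem}\label{thmspan}
Let $\C$ be an anomaly-free modular category in characteristic zero. There is a $g_0$ with the following property. For $g\ge g_0$ and projective $X$, every $\Gamma_g$-invariant linear form on $\C(X,\F^{\otimes g})$ is a sum of coefficients of correlators of infinitesimal deformations of Lagrangian superalgebras in $\M(\C)$.
\end{theorem}

The algebra $B/\m$ can be smaller than $L$. We will enlarge it to $L$ by adding holes to the surface. The following lemma then provides flatness.

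\begin{lemma}\label{lemthick}
Let $L'$ be a finite commutative algebra with trivial twist, and let $\n$ be a nilpotent ideal with $L'/\n=L\in\M(\C)$. Put $R=\Hom^s(I,L')$. Then $\n=R_+L'$, and $\Hom^s(P,L')$ is free over $R$. Two lifts of $\varphi$ with invariant powers differ by a unit of $R$.
\end{lemma}

\begin{proof}
For a finite local $L'$-module $M$, the quotients $M\n^j/M\n^{j+1}$ are local $L$-modules, hence trivial. If $M/M\n\cong L$, then $M\n^j/M\n^{j+1}$ is a quotient of $\n^j/\n^{j+1}$. In that case $M$ is no longer than $L'$.

Let $M\to L'$ be a surjection of finite local modules. Choose a minimal submodule $M'$ that maps onto $L'$. Some summand $L$ of $M'/M'\n$ maps onto $L'/\n$. Since $\n$ is nilpotent, its preimage in $M'$ maps onto $L'$. By minimality, $M'/M'\n\cong L$. The length estimate now gives $M'\cong L'$. So $L'$ is projective among finite local modules, and $\Hom^s(I,-)$ is exact on them.

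It follows that $\dim R$ is the length of the module $L'$, and that $\n=R_+L'$. The $R$-module $\Hom^s(P,L')$ therefore has $\dim\Hom^s(P,L)$ generators, and its dimension is $\dim R\cdot\dim\Hom^s(P,L)$. So it is free.

Finally, form the local module $C_1$ of Proposition~\ref{propcorr} for $L'$, using $\hF$ in place of $\F$. Then $C_1/C_1\n\cong L$. A lift $\varphi'$ with invariant powers induces a surjection $C_1\to L'$. Indeed, the $\varphi'^h$ are fixed by pushing subsurfaces, and the resulting invariance under pushes of $L'$ is verified in the note following this proof. By the length estimate, this surjection is an isomorphism. Two such isomorphisms differ by a unit of $R$.
\end{proof}

For the invariance used in the last step, and to fix the meaning of a deformation when $\varphi'$ does not generate $L'$, we include in the definition of a lift the same requirement as for a handle morphism: \emph{$\pi_{L'}$ is fixed by all pushes of $L'$}. The deformations constructed below have this property.

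\begin{proof}[Proof of Theorem~\ref{thmspan}]
The invariant forms are the linear forms on $\Hom^s(X,B_g)$. Let $J\subset B$ be the intersection of the kernels of the maps $B\to L'$, over all infinitesimal deformations. This ideal is graded, because we may rescale $\varphi'$. If $J_g=0$, then $B_g$ embeds into a finite product of algebras $L'$, and the claim follows by dualizing. So it suffices to show that $J$ is finite.

Suppose that it is not, and let $\mathfrak a$ be its annihilator. Since $J$ is finitely generated, $B/\mathfrak a$ is not finite. By Proposition~\ref{prophilbert}(2), $\mathfrak a$ lies in a maximal ideal $\m\neq B_+$ with finite quotient. Let $(L,\varphi)$ be the corresponding pair.

\emph{Adding holes.} Choose an epimorphism $f:Y\to L$ with $Y\in\E$ projective, and put
\[
B'=\bigoplus_{g,n}\big(\hF^{\otimes g}\otimes Y^{\otimes n}\big)_{\Gamma_g^n}.
\]
This is a bigraded commutative algebra with trivial twist. It is generated by $\hF\oplus Y$, and its part with $n=0$ is $B$. The group $\Gamma_g^n$ is generated by $\Gamma_g$, the framed braids on the holes, and the pushes. Hence the maps $\varphi^g\cdot f^n$ are invariant, by Proposition~\ref{propcorr}. They define a surjection $B'\to L$, whose kernel we call $\n$.

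By Lemma~\ref{lemthick}, each $L'=B'/\n^j$ is an infinitesimal deformation of $(L,\varphi)$. Its map $\pi_{L'}$ is fixed by all pushes, since pushing a subsurface is a mapping class. So $J\subset\bigcap_j\n^j$. By Corollary~\ref{corkrull}, the annihilator of $J$ in $B'$ is not contained in $\n$. It therefore has a bihomogeneous component $\Delta\subset B'_{h,n}$ with non-zero image in $L$.

\emph{Closing the holes.} Let $P\Gamma_g^n\subset\Gamma_g^n$ be the subgroup that fixes each hole. Summing over braids that represent its $n!$ cosets gives a transfer from $\Gamma_g^n$-coinvariants to $P\Gamma_g^n$-coinvariants. Next, attach a disk with $n$ holes labeled $Y^\vee$ along the outer boundary, and join the holes in pairs. By (M1), the resulting map is equivariant for $P\Gamma_g^n\to\Gamma_{g+n}$. No character occurs, because $P\Gamma_g^n$ is perfect after increasing $g$. Up to parity, we obtain maps
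\[
\gamma:B'_{g,n}\otimes(Y^\vee)^{\otimes n}\to B_{g+n}
\]
that commute with left multiplication by $B$. From $J\Delta=0$ we deduce that $\gamma(\Delta\otimes(Y^\vee)^{\otimes n})\subset\mathfrak a\subset\m$. So this object maps to zero in $L$.

We compute this map. Let $f_1,\dots,f_r$ be a homogeneous basis of $\Hom^s(Y,L)$. The module $UY$ is projective. By the proof of Proposition~\ref{propcorr}, $\varphi_Y$ is the surjection $(f_1,\dots,f_r)$ onto the largest trivial quotient of $UY$, followed by an injection. Hence $\varphi\iota_Y=\sum_if_i'\cdot f_i$ for linearly independent $f_i'\in\Hom^s(Y^\vee,L)$. The map $\Delta\otimes(Y^\vee)^{\otimes n}\to L$ is therefore
\[
\sum_{i_1,\dots,i_n}\Delta(f_{i_1},\dots,f_{i_n})\cdot f_{i_1}'\cdots f_{i_n}' .
\]
Here $\Delta(f_{i_1},\dots,f_{i_n}):\Delta\to L$ is the transfer followed by $\varphi^h\cdot f_{i_1}\cdots f_{i_n}$.

In the tensor category $\E_L$, tensor products of linearly independent morphisms to the unit are linearly independent. So all $\Delta(f_{i_1},\dots,f_{i_n})$ vanish, and by multilinearity $\Delta(f,\dots,f)=0$. But this map is $n!$ times the non-zero map $\Delta\to L$, a contradiction.
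\end{proof}

\begin{remark}[Closed surfaces]
For $X=I$, the action on \eqref{block} descends up to coherent homotopy to the mapping class group of the closed surface \cite{SW19,SW21}. The upper bound and the vanishing range of Theorem~\ref{thmgrowth} pass to these homotopy orbits. The Gysin sequence for the boundary twist bounds the $i$-th homology for the once-marked surface by $\sum_{j\ge0}\dim\MH_{i-2j}(g;I)$. For $g\ge2$, the Becker--Gottlieb transfer shows that this homology surjects onto that for the closed surface.
\end{remark}

\end{document}
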